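\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\img}[1]{\mathrm{IMG}(#1)}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\inform}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\title{Growth of iterated monodromy groups of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the growth type of the iterated monodromy group of every
post-critically finite polynomial $z^2+c$. For $c\ne 0,-2$ the growth is
exponential if small Julia sets of some renormalization touch at a point
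that is not post-critical, and is intermediate otherwise. In particular,
we prove Nekrashevych's conjecture on the non-renormalizable case.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We find out for which post-critically finite polynomials $f(z)=z^2+c$ the
iterated monodromy group $\img f$ has polynomial, intermediate, or
exponential word growth.

Let us begin with two examples. The endomorphism of the projective plane
studied in~\cite{nek:mating} has invariant lines on which it is conjugate to
$z^2+c$ for $c\approx-0.228\pm1.115i$ and for $c\approx-1.5437$. The
corresponding groups are generated by
\[s_1=\sigma,\qquad s_2=(1,s_1)\ \text{ or }\ (s_1,1),\qquad s_3=(s_3,s_2).\]
The first group, related to the twin dragon curve, has intermediate
growth~\cite{dkrwz}. The second polynomial is a tuning of $z^2-1$, and
$\img{z^2-1}$ has exponential growth~\cite{gz}. Nevertheless, the second group
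also turns out to have intermediate growth. The reason is that the point at
which its two small Julia sets touch is post-critical.

Let $\alpha$ be the fixed point of $f$ that separates $0$ from $c$ in the
Hubbard tree. We call $f$ \emph{split} if the tree is a union of $d\ge2$
subtrees that meet pairwise only at $\alpha$ and are permuted cyclically by
$f$. This means that $f$ has a satellite or a crossed renormalization whose
small Julia sets meet at $\alpha$, see~\cite{mcm}. If $f$ is renormalizable
but not split, then its first renormalization is \emph{primitive} (the small
Julia sets are disjoint), and we can pass to the renormalized polynomial, see
Subsection~\ref{ss:primitive}. After finitely many such steps, possibly none,
we reach a polynomial $f_*$ which is split, non-renormalizable, or equal to
$z^2$.

\begin{theorem}\label{th:main}
Let $f(z)=z^2+c$ be post-critically finite, and $c\ne0,-2$. If $f_*$ is split
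and its fixed point $\alpha$ is not post-critical, then $\img f$ has
exponential growth. In all other cases $\img f$ has intermediate growth.
\end{theorem}

For $c=0$ and $c=-2$ the group is infinite cyclic and infinite dihedral,
respectively. Thus the theorem classifies all quadratic cases.

\begin{corollary}\label{cor:conj}
If $0$ is strictly preperiodic, $f$ is not renormalizable, and $c\ne-2$, then
$\img f$ has intermediate growth. If $0$ is periodic and $c\neq0$, then the
growth is exponential if $f_*$ is split, and intermediate otherwise.
\end{corollary}

The first statement was conjectured by V.~Nekrashevych, see~\cite{dkrwz,hm}.
It was proved for $z^2+i$ by K.-U.~Bux and R.~P\'erez~\cite{bp}, and for two
more polynomials in~\cite{dkrwz}, where it is also shown that the method
of~\cite{bp} does not always apply. Its analog in degree three is
false~\cite{hm}. Exponential growth was known for quadratic polynomials with
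touching Fatou components and for examples obtained from them by tuning,
see~\cite{gz,bm,dkrwz,hm}. The main new part of Theorem~\ref{th:main} is
therefore the upper bound. Our proof gives no explicit estimate of the growth
function.

The following picture is behind the proof. A word in the generators is a walk
on the Hubbard tree, and its sections are the lifts of the walk. If the growth
is exponential, then there is a stationary random walk of positive entropy
none of whose lifts ever turns back inside an edge. At any moment most lifts
are inside edges, and each of them has a direction. This direction can be read
from the past, as the direction of the last movement, and from the future, as
the direction of the next one. But the past and the future of a stationary
process share only a sublinear amount of information. We show that the
directions at the two ends of a time interval essentially determine the group
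element traced in between. This is a contradiction.

Three ingredients are borrowed. Reduction to words that lose no length in
their sections is used in~\cite{bp,fr}. Counting traverses of long pieces of
Schreier graphs comes from~\cite{nek:pal,bnz}. Comparison of the entropy of a
random element with the entropy of its sections is due to
V.~Kaimanovich~\cite{kai}.

Section~\ref{s:trees} recalls the wreath recursions of the groups and
describes their Hubbard trees. In Section~\ref{s:exp} we find free
subsemigroups. Section~\ref{s:paths} introduces walks, their lifts, and their
directions, and constructs the stationary process. In Section~\ref{s:nonsplit}
we treat polynomials that are not split; this is enough for the upper bounds in
Corollary~\ref{cor:conj}. The last section deals with split polynomials whose
fixed point is post-critical, and finishes the proof of Theorem~\ref{th:main}.

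\section{Self-similar groups and Hubbard trees}\label{s:trees}

\subsection{Kneading groups}
Let $X=\{0,1\}$. The \emph{section} $g|_v$ of an automorphism $g$ of the tree
$X^*$ is defined by $g(vw)=g(v)g|_v(w)$, see~\cite{nek:book}. We write
$g=(g|_0,g|_1)$ if $g$ fixes the first level, and $\sigma$ for the
transposition of the first letter.

Let $f(z)=z^2+c$ be post-critically finite, $c_k=f^k(0)$, and
$P=\{c_k:k\ge1\}$. Suppose that $c\ne0$, and let $T$ be the Hubbard tree of
$f$. We use the following standard facts~\cite{dh,bs}.
\begin{enumerate}
\item[(H1)] The tree $T$ is spanned by $P$, contains $0$, and has $c$ as an
endpoint. We have $f(T)=T$ and $T=T_0\cup T_1$, where $T_0$ and $T_1\ni c$ are
subtrees, $T_0\cap T_1=\{0\}$, and $f$ is injective on each of them.
\item[(H2)] There is a fixed point $\alpha$ inside the arc $[0,c]$. The map $f$
permutes the germs of $T$ at $\alpha$ transitively.
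\item[(H3)] Let the vertex set $V$ consist of $P$, $\alpha$, and the branch
points. Then $f(V)\subset V$, and every closed edge has an iterated image
containing $0$.
\end{enumerate}

For $p\in P\setminus\{0\}$ define $\kappa(p)\in X$ by $p\in T_{\kappa(p)}$, and
put $\kappa(0)=1$. Define automorphisms $s_p$, for $p\in P$, as follows. The
generator $s_c$ changes the first letter and the others do not. The sections
are
\[s_{f(p)}|_{\kappa(p)}=s_p\qquad(p\in P),\]
and all remaining sections at the first level are trivial. Let $G=G_f$ be the
group generated by the elements $s_p$. Neither interchanging the letters nor
changing $\kappa(0)$ changes it up to isomorphism. If $0\notin P$, then the
generators are involutions. We put $G_{z^2}=\Z$.

\begin{theorem}[Bartholdi and Nekrashevych~\cite{bn}]\label{th:bn}
The group $\img f$ is isomorphic to $G_f$. It is weakly branch if $c\ne0,-2$.
\end{theorem}

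A weakly branch group contains direct products of arbitrarily many infinite
groups, so it is not virtually nilpotent. By Gromov's theorem~\cite{gromov} it
does not have polynomial growth. It remains to decide when the growth is
exponential.

\subsection{Split polynomials}

\begin{proposition}\label{pr:split}
Either every edge at $\alpha$ has an iterated image equal to $T$, or $f$ is
split. In the second case we can write $T=\bigcup_{j\in\Z/d}A_j$, where
$d\ge2$, the subtrees $A_j$ meet pairwise only at $\alpha$,
$f(A_j)=A_{j+1}$, $c\in A_1$, $0\in A_d$, and every edge at $\alpha$ has an
iterated image equal to some $A_j$. If, in addition, $\alpha\in P$, then the
last property holds for all edges.
\end{proposition}

\begin{proof}
Let $e_1,\dots,e_q$ be the edges at $\alpha$, numbered so that
$f(e_i)\supset e_{i+1}$ and $e_1$ points towards $c$. The subtrees
$f^{kq}(e_i)$ increase with $k$, so they stabilize at a subtree $A_i$, and
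$f(A_i)=A_{i+1}$. The union of the trees $A_i$ is connected and invariant, and
contains $0$ by (H3). Hence it is $T$.

The set of $k\in\Z/q$ such that $e_{i+k}\subset A_i$ does not depend on $i$
and is closed under addition. So it is generated by a divisor $d$ of $q$. Then
$A_i$ depends only on $i$ modulo $d$, and different trees $A_i$ meet only at
$\alpha$. The two cases are $d=1$ and $d\ge2$.

If $\alpha\in P$, then by (H3) every edge has an image containing $\alpha$, and
hence containing some $e_i$.
\end{proof}

\subsection{Primitive renormalization}\label{ss:primitive}
The upper bounds will use only the following structure.

\begin{defi}
A \emph{tree model} of $G_f$ consists of a finite tree $T$ with vertex set $V$,
a continuous map $T\to T$, also denoted $f$, a point $0\in T$, a partition of
the edges into \emph{classes} $A_j$, $j\in\Z/d$, and a placement of the points
of $P$ at vertices, such that:
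\begin{enumerate}
\item $f(V)\subset V$; the tree is a union of non-degenerate subtrees
$T_0,T_1$ meeting at $0$; $f$ is injective on each of them; and $c=f(0)$ is
an endpoint lying in $A_1$;
\item the placement commutes with $f$, puts the critical value at $c$, and
puts each $p\in P$ in $T_{\kappa(p)}$;
\item $f(A_j)=A_{j+1}$, and there is a multiple $k_0$ of $d$ such that
$f^{k_0}(e)=A_j$ for every edge $e$ of $A_j$.
\end{enumerate}
The \emph{vertex group} of a vertex is generated by the elements $s_p$ for $p$
placed at it.
\end{defi}

If $f$ is split and $\alpha\in P$, then the Hubbard tree is a tree model, by
Proposition~\ref{pr:split}. Note that $0\notin V$ in this case.

Suppose now that $c\ne0$ and $f$ is not split. Call an edge \emph{long} if it
has an iterated image equal to $T$, and \emph{short} otherwise. Let $Y$ be the
union of the vertices and the short edges. Then $f(Y)\subset Y$, so $f$ acts on
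the set of components of $Y$. Let $Y_i$ be the component of $c_i$.

If $Y_1$ is not periodic, then no periodic component contains $0$. By (H3),
periodic components have no edges, so there are no short edges at all. This is
the non-renormalizable case.

If $Y_1$ has period $n$, then $n\ge2$, since $P$ spans $T$, and $0\in Y_n$ by
(H3). The subtree spanned by $P\cap Y_n$, with the map $f^n$, is the Hubbard
tree of a post-critically finite quadratic polynomial $f'$, possibly $z^2$.
This is the \emph{primitive renormalization} of $f$, see~\cite{dh2,mcm}. It has
fewer post-critical points than $f$.

\begin{proposition}\label{pr:model}
If $c\ne0$ and $f$ is not split, then $G_f$ has a tree model with $d=1$. Its
non-trivial vertex groups have order two if $Y_1$ is not periodic, and are
isomorphic to $G_{f'}$ otherwise.
\end{proposition}

\begin{proof}
If $Y_1$ is not periodic, take the Hubbard tree. Otherwise collapse every
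component of $Y$ to a vertex. The image of a long edge contains a long edge, so
$f$ induces a map on the new vertices which is injective on each side of $Y_n$.
Extend it by mapping each edge homeomorphically onto an arc. The resulting map
is injective on each side, and every edge eventually covers the whole tree.

Endpoints of the new tree are among $Y_1,\dots,Y_n$, and the valence does not
decrease along this sequence. So $Y_1$ is an endpoint. Both sides are
non-degenerate, since otherwise the map would permute the edges, and there are
at least two of them.

For $2\le i\le n$, the generators placed at $Y_i$ are either all of the form
$(s_p,1)$ or all of the form $(1,s_p)$, where $p$ runs through $P\cap Y_{i-1}$.
This identifies the $n$ vertex groups with each other. After this
identification, the recursion for the generators placed at $Y_1$ is the
recursion defining $G_{f'}$, up to interchanging the letters. An element of the
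vertex group is trivial if and only if all its iterated sections in this
recursion fix the first level. Hence the vertex group is isomorphic to
$G_{f'}$.
\end{proof}

\section{Exponential growth}\label{s:exp}

\begin{proposition}\label{pr:exp}
If $f$ is split and $\alpha\notin P$, then $G_f$ contains a free semigroup of
rank two.
\end{proposition}

\begin{proof}
The sets $P\cap A_j$ partition $P$. A \emph{$j$-product} is a product, in any
order, of all generators $s_p$ with $p\in A_j$, each taken once. We have
$A_j\subset T_1$ for $j\ne d$. So for $j\ne1$ a $j$-product has the form
$(1,x)$, where $x$ is a $(j-1)$-product. A $1$-product changes the first
letter, and both sections of its square are $d$-products.

It follows by induction that the length of the cycle of a $j$-product through
$1^n$ doubles once in every $d$ levels. Let $2^n-\rho_n(j)$ be the number of its
cycles on $X^n$. Then
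\[\rho_n(j)=\rho_{n-1}(j-1)\quad(j\ne1),\qquad
\rho_n(1)=2^{n-1}+\rho_{n-1}(d),\]
hence $\sum_j\rho_n(j)=2^n-1$. A similar induction shows that a product of all
generators is transitive on $X^n$.

Fix $j$-products $x_1,\dots,x_d$, and connect each word of $X^n$ to the $d$
cycles containing it. We get a connected graph with $d2^n$ edges and $d2^n+1$
vertices, i.e., a tree.

Apply to $1^n$ a non-empty positive word in $x_1,x_2$, which is shorter than
both cycles through $1^n$, and in which $x_i$ acts first. The point moves along
its $x_i$-cycle. It can return to this cycle only at the place where it left
it, and it cannot go all the way around. So it ends in the branch of the tree
at $1^n$ that contains this cycle. As $n$ is arbitrary, a non-empty positive
word is non-trivial, and its value determines which letter acts first. Hence
$x_1,x_2$ generate a free semigroup.
\end{proof}

\section{Paths and their lifts}\label{s:paths}

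From now on we work with a tree model of one of two kinds:
\begin{enumerate}
\item[(A)] $d=1$, and the vertex groups have subexponential growth;
\item[(B)] the Hubbard tree of a split polynomial such that $\alpha\in P$.
\end{enumerate}
We denote by $C$ various constants. They do not depend on lengths of paths or
on levels of $X^*$.

\subsection{Lifts}
A \emph{path} is a continuous piecewise monotone motion in $T$ which, while it
is at a vertex, may perform \emph{letters} $s_p^{\pm1}$ for $p$ placed at this
vertex. A finite path $\gamma$ represents the composition $g(\gamma)\in G$ of
its letters, in the order of their occurrence. The letters $s_c^{\pm1}$ are
called \emph{swaps}. They are performed only at the endpoint $c$.

An \emph{edge path} is a sequence of \emph{steps}, each of which is a letter or
a traversal of an edge. The \emph{reduction} $\bar\gamma$ of a path is the edge
path formed by its complete traversals and its letters. In case (B) we also
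cancel squares of letters, and consider only edge paths without two consecutive
letters.

For $\epsilon\in X$, let $\phi_\epsilon:T\to T_\epsilon$ be the nearest point
retraction onto $f(T_\epsilon)$ followed by the inverse of $f|_{T_\epsilon}$.
Note that $\phi_0(c)=\phi_1(c)=0$. The \emph{lift} $\gamma_\epsilon$ of a path
$\gamma$ is the motion $\phi_{\epsilon(t)}(\gamma(t))$, where the \emph{address}
$\epsilon(t)$ is initially $\epsilon$ and changes at every swap. When $\gamma$
performs a letter $s$, the lift performs $s|_{\epsilon(t)}$, if it is
non-trivial. By the definition of a tree model, $\gamma_\epsilon$ is a path.

Iterating, we get lifts $\gamma_v$ for $v\in X^*$, and
$g(\gamma_v)=g(\gamma)|_v$. The lift whose current address is
$u=u_1\dots u_n$ is located at $\phi_u(\gamma(t))$, where
$\phi_u=\phi_{u_n}\circ\dots\circ\phi_{u_1}$. The map $\phi_u$ sends an open
edge either to a point, or homeomorphically into an open edge. Therefore
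lifting commutes with reduction, up to a bounded number of steps at the ends of
each lift.

Call $x\in T$ \emph{generic} if its forward orbit avoids $V$. All but countably
many points are generic. Let $N_\gamma(x)$ be the number of times $\gamma$
crosses $x$. The lift with current address $\epsilon$ crosses a generic point
$x\in T_\epsilon$ exactly when $\gamma$ crosses $f(x)$, and the other lift is
then not at $x$. Hence
\begin{equation}\label{eq:sum}
N_{\gamma_0}(x)+N_{\gamma_1}(x)=N_\gamma(f(x)).
\end{equation}
There are generic points $x\in T_0$, $x'\in T_1$ close to $0$ such that
$f(x)=f(x')$. For them and for \emph{each} $\epsilon\in X$ we have
\begin{equation}\label{eq:half}
N_{\gamma_\epsilon}(x)+N_{\gamma_\epsilon}(x')=N_\gamma(f(x)).
\end{equation}
Finally, the total number of letters $s_p^{\pm1}$ in the lifts of level $n$ is
equal to the number of letters $s_{f^n(p)}^{\pm1}$ in $\gamma$. Together
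with~\eqref{eq:sum}, this shows that the reduced lifts of level $n$ of an edge
path of length $t$ have total length at most $Ct$.

\subsection{Entropy}
Bi-infinite edge paths form a subshift over a finite alphabet. By a
\emph{measure} we mean a finite shift-invariant measure $\mu$ on it. Let
$H_t(\mu)$ be the mass of $\mu$ times the Shannon entropy $H$ of
$g(\gamma_{[0,t)})$ with respect to the normalized measure. This sequence is
subadditive. Put
\[h(\mu)=\lim_{t\to\infty}H_t(\mu)/t=\inf_t H_t(\mu)/t.\]
The function $h$ is homogeneous, affine, and upper semicontinuous. Consequently,
it is the integral of its values on the ergodic components, see~\cite{dow}.

\begin{lemma}\label{lem:empirical}
Suppose that for a sequence of numbers $\ell\to\infty$ we have random lists of a
fixed number of edge paths, of total length at most $C\ell$. Suppose that, for
every finite edge path $W$, the expected number of occurrences of $W$ in the
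list, divided by $\ell$, converges to $\mu[W]$. If $H_\ell$ is the entropy of
the list of represented elements, then $h(\mu)\ge\limsup H_\ell/\ell$.
\end{lemma}

\begin{proof}
Fix $t$. Cut every path into blocks of length $t$, with a uniformly random
offset. The list of elements is determined by the numbers of blocks, by bounded
leftovers, and by the elements represented by the blocks. Subadditivity and
concavity of entropy give $H_\ell\le\ell H_t(\mu)/t+o(\ell)$.
\end{proof}

We write $\inform$ for mutual information. For a probability measure, let
$h_0$ be the entropy of the shift. Then
\begin{equation}\label{eq:past}
\inform(\gamma_{(-\infty,0)};\gamma_{[0,t)})=H(\gamma_{[0,t)})-th_0=o(t).
\end{equation}
Let $Z$ be a discrete random variable that is a function of the past
$\gamma_{(-\infty,0)}$ and of another discrete variable $F$. The chain rule
gives, for every $t$,
\begin{equation}\label{eq:shared}
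H(Z)\le \inform(\gamma_{(-\infty,0)};\gamma_{[0,t)})+2H(F)+
H(Z\mid\gamma_{[0,t)},F).
\end{equation}

\subsection{Taut paths}

\begin{defi}
A path is \emph{taut} if neither it nor any of its lifts turns back inside an
edge. Equivalently, none of them crosses a generic point twice without visiting
a vertex in between.
\end{defi}

Bi-infinite taut edge paths form a subshift. We call a measure \emph{taut} if
it is supported on this subshift.

\begin{proposition}\label{pr:taut}
If $G$ has exponential growth, then there is a taut measure $\mu$ such that
$h(\mu)>0$.
\end{proposition}

\begin{proof}
Suppose that the ball of radius $\ell$ has at least $e^{\omega\ell}$ elements
for all $\ell$, where $\omega>0$. Represent a uniformly random element of the
ball by an edge path $\gamma$ of length at most $C\ell$. Pass to a subsequence
along which, for every $n$, the lists $(\bar\gamma_v)_{v\in X^n}$ converge to a
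measure $\mu_n$ in the sense of Lemma~\ref{lem:empirical}. The masses of the
measures $\mu_n$ are bounded. An element is determined by its action on $X^n$
and its sections, so $h(\mu_n)\ge\omega$. Let $\mu$ be a limit point of the
sequence $\mu_n$. Then $h(\mu)\ge\omega$.

Let $a_n(e)$ be the $\mu_n$-frequency of traversals of an edge $e$. Let $x\in e$
be generic and $f^k(x)\in e'$. By~\eqref{eq:sum}, the level $k$ lifts of the
paths $\bar\gamma_v$, $v\in X^n$, cross $x$ with total frequency $a_n(e')$.
Every traversal of $e$ accounts for at least one crossing. Hence
$a_{n+k}(e)\le a_n(e')$. Moreover, the frequency of pairs of consecutive
crossings of $x$ without a vertex in between is at most
$a_n(e')-a_{n+k}(e)$.

Let $a^-_n(j)$ and $a^+_n(j)$ be the minimum and the maximum of $a_n$ on the
class $A_j$. Then
\[a^+_{n+1}(j-1)\le a^+_n(j),\qquad a^+_{n+k_0}(j)\le a^-_n(j).\]
So, if $j+n$ is kept constant modulo $d$, then $a^+_n(j)$ and $a^-_n(j)$ have a
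common limit. It follows that $a_n(e')-a_{n+k}(e)\to0$. Therefore
$\mu_n[W]\to0$ for every finite edge path $W$ that is not taut.
\end{proof}

\subsection{States}
Let $I\subset\Z/d$ be non-empty; in case (A) it is the whole of $\Z/d$. An
\emph{$I$-path} is a path in $\bigcup_{j\in I}A_j$. A word $v_1\dots v_n$ is
\emph{active} if $v_k=1$ whenever $k\notin I$ modulo $d$.

In case (B) we have $T_0\subset A_d$, $f(T_0)\subset A_1$, and
$-\alpha\in P\cap T_0$. If $1\notin I$, then an $I$-path $\gamma$ has no swaps,
and $\gamma_0$ stays at $-\alpha$, performing $s_{-\alpha}$ whenever $\gamma$
performs $s_\alpha$. It follows by induction that $I$-paths permute the active
words, that their active lifts of level $n$ are $(I-n)$-paths, and that the
other lifts do not move.

\begin{defi}
Consider a taut $I$-path with an infinite past, during which every active lift
has moved. Its \emph{state} at a given moment consists of its position $y$ and,
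for every active word $u$ such that $\phi_u(y)\notin V$, of the direction of the
last movement of the lift with current address $u$. The \emph{$K$-state} is the
part of these data with $|u|\le K$.
\end{defi}

If $S$ is a state, then we denote by $S_u$ the state of the lift with current
address $u$. By tautness, \emph{the direction of the last movement of a lift
inside an edge is also the direction of its next movement}. Whether a
continuation of the path is taut depends only on the state. For a given segment
of a taut path, the $K$-state at either end determines the $K$-state at the
other end.

Choose the smallest $k\ge0$ for which there is a point $z\notin V$ with
$f^k(z)=0$. In case (B) we have $k=0$. In case (A) such a point exists, because
the image of an open edge under $f^{k_0}$ meets both sides of $0$. Put
$K_0=\max(k_0,k+1)$. A \emph{boundary term} is a quantity of the form
$\psi(S')-\psi(S)$, where $S$ and $S'$ are the initial and the final states of
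a path, and $\psi$ depends only on the $K_0$-state.

\begin{lemma}\label{lem:boundary}
Let $\gamma$ be a finite segment of a taut $I$-path, and let $x,y$ be generic
points of one class. Then $|N_\gamma(x)-N_\gamma(y)|\le C$. If the states of
the path are defined, then:
\begin{enumerate}
\item $N_\gamma(x)-N_\gamma(y)$ is a boundary term;
\item if $1\in I$, $y$ is close to $c$, and $\gamma$ has $m$ swaps, then
$2m-N_\gamma(y)$ is a boundary term modulo $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $x,y$ lie in one edge. Put $\psi=1$ if the path is between
them and is directed from $x$ to $y$, put $\psi=-1$ if it is between them with
the opposite direction, and $\psi=0$ otherwise. Then $N_\gamma(x)-N_\gamma(y)$
is the increment of $\psi$.

In general, choose preimages $\tilde x,\tilde y$ of $x,y$ under $f^{k_0}$ in one
edge, and add the differences for all lifts of level $k_0$,
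using~\eqref{eq:sum}. The sum of the boundary terms does not depend on how the
lifts are permuted. This proves the inequality and (1).

By minimality of $k$, the points $z,\dots,f^{k-1}(z)$ are different from $0$,
and $f(z),\dots,f^k(z)$ are different from $c$. So $f^k$ maps a small arc $J$
around $z$ homeomorphically onto a neighborhood of $0$. We may assume that
$f^{k+1}(J)=[y,c]$. There is a word $w$ of length $k$ such that, while $\gamma$
is in $[y,c]$, the lifts with current addresses $0w$ and $1w$ are in the two
different halves of $J$. A swap exchanges these two addresses, and no other
letter changes them.

Both lifts must pass through $J$ without turning back. Hence every complete stay
of $\gamma$ in $[y,c]$ contains an odd number of swaps. During the stay, the
parity of the number of swaps made so far is determined by the direction of the
lift with current address $0w$. Put $\psi$ equal to this parity plus one during
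a stay, and to zero otherwise. Then $m$ is congruent modulo $2$ to the number
of entries into $[y,c]$ plus the increment of $\psi$. Twice the number of
entries differs from $N_\gamma(y)$ by a boundary term. This proves (2).
\end{proof}

\section{Polynomials that are not split}\label{s:nonsplit}

In this section we consider case (A). Fix a generic point $x_0$. It follows
from~\eqref{eq:half} and Lemma~\ref{lem:boundary} that
$|N_{\gamma_\epsilon}(x_0)-N_\gamma(x_0)/2|\le C$ for every taut $\gamma$.
Summing a geometric series, we get
\begin{equation}\label{eq:even}
\bigl|N_{\gamma_v}(x)-2^{-|v|}N_\gamma(x_0)\bigr|\le C
\end{equation}
for all $v\in X^*$ and all generic $x$. In particular, states are defined for
every taut edge path with infinitely many traversals in the past.

\begin{lemma}\label{lem:rigid}
Let $\gamma,\gamma'$ be segments of such paths. Suppose that they have the same
initial $(n+K_0)$-state and the same final $(n+K_0)$-state, and that
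$N_\gamma(x_0)=N_{\gamma'}(x_0)$. Then $g=g(\gamma)$ and $g'=g(\gamma')$ act on
$X^n$ in the same way.
\end{lemma}

\begin{proof}
If $|v|\le n$ and $g(v)=g'(v)$, then $\gamma_v$ and $\gamma'_v$ have equal
boundary terms. So $N_{\gamma_v}-N_{\gamma'_v}$ is a constant $\Delta_v$ on
generic points. We have $\Delta_\emptyset=0$.

Suppose that $|v|<n$, $g(v)=g'(v)$, and $\Delta_v=0$. By
Lemma~\ref{lem:boundary}(2), the numbers of swaps in $\gamma_v$ and $\gamma'_v$
have the same parity. Hence $g(v\epsilon)=g'(v\epsilon)$ for both letters
$\epsilon$. Then $2\Delta_{v\epsilon}=\Delta_v=0$ by~\eqref{eq:half}, and the
induction goes on.
\end{proof}

\begin{proposition}\label{pr:caseA}
In case \textup{(A)} the group $G$ has subexponential growth.
\end{proposition}

\begin{proof}
By Proposition~\ref{pr:taut}, it is enough to show that $h(\mu)=0$ for every
taut probability measure $\mu$. Almost every path either traverses no edges, or
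crosses $x_0$ with positive frequency in both directions of time.

Fix a large number $M$. Choose $L$ so that elements of length at most $M$ are
distinguished by their action on $X^L$. Denote $\gamma=\gamma_{[0,t)}$,
$g=g(\gamma)$, and $F=N_\gamma(x_0)$. Then $H(F)\le\log(t+1)$. If $F=0$, then
$g$ is a product of a bounded number of elements of vertex groups, so there are
only $e^{o(t)}$ possibilities for it.

If $F\ge1$, define $n$ by $2^n\le F<2^{n+1}$, and put $K=n+L+K_0$. Let $Z$ and
$Z'$ be the $K$-states at the moments $0$ and $t$; they are empty if $F=0$. We
claim that
\begin{equation}\label{eq:small}
H(Z)+H(Z')=o(t).
\end{equation}
The variable $Z$ is a function of the past and of $F$. It is also determined by
$F$ and by any segment of the future during which all lifts of level at most
$K$ move. By~\eqref{eq:even}, it is enough for the segment to cross $x_0$ at
least $C2^{L+K_0}F$ times. Fix $R>C2^{L+K_0}$. By the ergodic theorem,
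$\gamma_{[0,Rt)}$ is such a segment with probability tending to one. Since $Z$
consists of $O(t)$ bits, we get $H(Z\mid\gamma_{[0,Rt)},F)=o(t)$.
Now~\eqref{eq:past} and~\eqref{eq:shared} give $H(Z)=o(t)$. The same argument
applies to $Z'$.

By Lemma~\ref{lem:rigid}, the variables $F,Z,Z'$ determine the action of $g$ on
$X^{n+L}$. For $v\in X^n$, let $\ell_v$ be the number of letters of $\gamma_v$.
Then $\sum_v\ell_v\le Ct$. If $\ell_v\le M$, then $g|_v$ is determined by this
action.

There are at most $Ct/M$ other words $v$, among $2^n\le t$ words in total.
Specifying them together with the numbers $\ell_v$ takes $O(t\log M/M)$ bits.
By~\eqref{eq:even}, each $\gamma_v$ traverses a bounded number of edges. So
$g|_v$ is a product of a bounded number of elements of vertex groups, of total
length at most $\ell_v$. For $\ell_v>M$ there are at most $e^{\eta(M)\ell_v}$
such products, where $\eta(M)\to0$ as $M\to\infty$.

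Together with~\eqref{eq:small}, this gives
$h(\mu)\le C(\log M/M+\eta(M))$. It remains to let $M\to\infty$.
\end{proof}

\section{Split polynomials with a post-critical fixed point}\label{s:split}

In case (B) different classes may be crossed at different rates,
so~\eqref{eq:even} and Lemma~\ref{lem:rigid} are not available. We replace the
first by an extremality argument, and the second by a parity relation coming
from the generator $s_\alpha$.

\begin{proposition}\label{pr:caseB}
In case \textup{(B)} the group $G$ has subexponential growth.
\end{proposition}

We assume throughout the section that the growth is exponential.

\subsection{Extremal measures}
Fix generic points $x_j\in A_j$. For a taut measure $\mu$, let $r_j(\mu)$ be the
frequency of crossings of $x_j$. By Lemma~\ref{lem:boundary} it does not depend
on the choice of $x_j$, and the mass of $\mu$ is comparable to
$\sum_jr_j(\mu)$. For $r\in\R^d_{\ge0}$ put
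\[\Lambda(r)=2\sum_jr_j-\Bigl(\sum_jr_j^2\Bigr)^{1/2}.\]
This function is homogeneous and symmetric, and is positive for $r\ne0$. It is
superadditive, with equality only for proportional vectors.

By compactness and Proposition~\ref{pr:taut}, the ratio
$h(\mu)/\Lambda(r(\mu))$ has a positive maximum on non-zero taut measures. Call
the maximizers \emph{extremal}. By superadditivity, almost all ergodic
components of an extremal measure $\mu$ are extremal, and their rate vectors
are proportional to $r(\mu)$. The set $\M_r$ of extremal measures with a given
rate vector $r$ is compact.

Consider the reduced lifts of level $n$ of a $\mu$-random path. By Poincar\'e
recurrence, those that move are bi-infinite. Let $\mu^{(n)}(B)$ be the mean
number, per step of the original path, of the steps of these lifts, viewed from
which the lift belongs to $B$. This is a taut measure. We have
$r_j(\mu^{(n)})=r_{j+n}(\mu)$ by~\eqref{eq:sum}, and $h(\mu^{(n)})\ge h(\mu)$ by
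Lemma~\ref{lem:empirical}. So $\mu^{(n)}$ is extremal if $\mu$ is.

Given an extremal measure with rate vector $r$, we always take
$I=\{j:r_j>0\}$. Let $b_n$ be the number of active words of length $n$. Note
that $\sum_{k\le n}b_k\le Cb_n$.

\begin{lemma}\label{lem:even}
Let $\mu\in\M_r$ be an ergodic probability measure. For every $\eps>0$ there is
$M_0(\eps)$ such that, if $d\mid n$ and $t\ge M_0(\eps)b_n$, then for
$\gamma=\gamma_{[0,t)}$ we have
\[\E\sum_{v}\sum_j\bigl|N_{\gamma_v}(x_j)-tr_j/b_n\bigr|\le\eps t,\]
where $v$ runs through the active words of length $n$.
\end{lemma}

\begin{proof}
Let $D(W)$ be the distance from the vector $(N_W(x_j))_j$ to the line $\R r$. It
is subadditive under concatenation. The continuous functions
$\nu\mapsto m^{-1}\int D(\gamma_{[0,m)})\,d\nu$ on $\M_r$ decrease along
$m=2^i$, and tend to zero by the ergodic theorem. By Dini's theorem they do so
uniformly. Cutting the lifts into blocks of length $m$, we get
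\[\E\sum_vD(\gamma_v)\le\frac tm\int D(\gamma_{[0,m)})\,d\mu^{(n)}+Cmb_n,\]
and $\mu^{(n)}\in\M_r$. So the left-hand side is an arbitrarily small multiple
of $t$ if $M_0$ is large.

Also, $\sum_vN_{\gamma_v}(x_j)=N_\gamma(x_j)+O(1)$, which is close to $tr_j$ in
the mean. For $j\in I$, let $Q_j$ be the probability distribution on active
words proportional to $N_{\gamma_v}(x_j)$. It follows that, with probability
close to one, all $Q_j$ are close to each other in $\ell^1$. It remains to show
that they are then close to the uniform distribution.

By~\eqref{eq:sum}, the marginal of $Q_j$ on words $v$ of length $k$ is
proportional to $N_{\gamma_v}(f^{n-k}(x_j))$. If $k\equiv j$, then this point
lies in $A_d$. By~\eqref{eq:half} and Lemma~\ref{lem:boundary}, the counts of
two words differing only in the last letter then differ by at most $C$. So,
changing $Q_j$ by $O(b_n/t)$ in $\ell^1$, we may assume that for $k\equiv j$ its
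$k$th letter is conditionally uniform given the previous letters.

Let $\theta$ be a cyclic permutation of $I$. For $0\le i<|I|$, let $R_i$ be the
distribution on active words whose $k$th letter, for $k\in I$ modulo $d$, has
the same conditional law as in $Q_{\theta^i(k)}$. Then $R_0$ is uniform, and
$\prod_iR_i=\prod_jQ_j$ pointwise. The geometric mean of the $Q_j$ is close to
each of them, so it has mass close to one. It is also the geometric mean of the
probability distributions $R_i$. The inequality between the arithmetic and the
geometric means is thus almost an equality, which forces every $R_i$ to be close
to this mean in $\ell^1$. In particular, $Q_j$ is close to $R_0$.
\end{proof}

Fixing $n$ and letting $\eps\to0$, we see that for every extremal measure almost
surely all active lifts move, in the future and hence in the past. So the states
are defined almost everywhere, and the $K$-state is a locally constant function
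of the path at almost every point.

\subsection{Parallel paths}
Two finite paths are \emph{parallel} if they are taut continuations of one
state $S$, are $I$-paths, and lead to one state. By Lemma~\ref{lem:boundary},
for parallel paths $\gamma,\gamma'$ we have
$N_\gamma(x)-N_{\gamma'}(x)=2w_j$ for all generic $x\in A_j$, where the numbers
$w_j$ are integers. We call $w=(w_j)$ their \emph{difference}. Denote
$g=g(\gamma)$ and $g'=g(\gamma')$. If $v$ is active and $g(v)=g'(v)$, then the
lifts $\gamma_v,\gamma_v'$ are parallel too.

\begin{lemma}\label{lem:parity}
All numbers $w_j$, for $j\in I$, have the same parity.
\begin{enumerate}
\item If they are even, then $g$ and $g'$ agree on the first level. If, in
addition, $1\notin I$, then $g|_0=g'|_0$.
\item If they are odd, then $g'^{-1}g$ is transitive on the active words of each
length, and the state $S$ is determined by $I$, $\gamma$, and $\gamma'$.
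\end{enumerate}
\end{lemma}

\begin{proof}
Let $k\in I$ modulo $d$. Add Lemma~\ref{lem:boundary}(2) over all active lifts
of level $k-1$ and use~\eqref{eq:sum}. We get that the total numbers of swaps in
these lifts of $\gamma$ and of $\gamma'$ differ by $w_k$ modulo $2$.

In every residue class we can choose $k$ such that $c_k=\alpha$. Then the swaps
of level $k-1$ correspond bijectively to the letters $s_\alpha$. They occur at
the address $\kappa(c_{k-1})\dots\kappa(c_1)$. This address is active, because
$\kappa(c_i)=0$ implies $d\mid i$. Hence every $w_j$, $j\in I$, is congruent to
the difference of the numbers of letters $s_\alpha$ in $\gamma$ and $\gamma'$.
This proves the first assertion and (1).

In the odd case, for every $k\in I$ the automorphism $g'^{-1}g$ exchanges the
children of an odd number of active words of length $k-1$. So it is transitive
on every level of the tree of active words.

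Follow an active lift forward along $\gamma$, then backward along $\gamma'$, and
so on. It goes through all active addresses of its level. Since $w\ne0$, it
moves at some moment. Until then its direction does not change. So its direction
in $S$ is determined by this first movement.
\end{proof}

Applying (1) inductively, we get the following.

\begin{corollary}\label{cor:odd}
If $g\ne g'$, then there is an active word $v$ such that $g(v)=g'(v)$ and the
difference of $\gamma_v$ and $\gamma'_v$ is odd.
\end{corollary}

\subsection{Frequent states}
Call a state $S$ \emph{frequent} if there is an extremal measure whose paths
pass with positive frequency through $S$, or through a state obtained from $S$
by performing a letter. (The second option is needed only because reduction
cancels letters.) If $S$ is frequent and $v$ is active, then $S_v$ is frequent,
as is seen from the measure $\mu^{(|v|)}$.

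\begin{lemma}\label{lem:frequent}
There are no frequent states.
\end{lemma}

\begin{proof}
A \emph{loop} at a state is a taut continuation returning to this state. It is
parallel to the constant path. Let $w(\ell)$ be the difference between a loop
$\ell$ and the constant path; it is non-zero if $\ell$ moves. Every frequent
state has a moving loop. Choose a frequent state $S$ and a moving loop $\ell$ at
it so that $\sum_jw_j(\ell)$ is the smallest possible.

Each cycle of $g(\ell)$ on the active words of length $n$ gives a loop at a
frequent state $S_v$, by concatenation of lifts. The vectors of these loops add
up to a cyclic shift of $w(\ell)$. By minimality, exactly one of them moves.
Call it $\ell_n$.

\emph{The vector $w(\ell)$ is odd.} Otherwise, choose $n$ such that
$w_1(\ell_n)$ is even and non-zero. Then both lifts of $\ell_n$ are loops, and
both move, by~\eqref{eq:half}. This contradicts uniqueness at level $n+1$.

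By Lemma~\ref{lem:parity}, $\ell_n$ therefore passes through all states $S_v$
for active $v\in X^n$, and it is a minimal loop at each of them.

\emph{For every loop $\ell'$ at $S$, the vector $w(\ell')$ is a multiple of
$w(\ell)$.} Since $f$ folds at $0$ and every edge eventually covers its class,
the length of the path $f^n|_e$ tends to infinity for every edge $e$. Choose $n$
so large that no lift of $\ell'$ of level $n$ traverses a whole edge. Consider
the loop $\ell''$ given by a cycle of $g(\ell')$ at this level. Each of its
traversals passes through some state $S_v$ inside the edge. A state inside an
edge determines the traversal, together with the states at both its ends. So
every traversal of $\ell''$ is also a traversal of $\ell_n$, with the same
states.

Suppose that a traversal $a$ is followed in $\ell''$ by a traversal $b$. Take
the part of $\ell_n$ from $b$ to $a$, and close it by the letters that $\ell''$
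performs between $a$ and $b$. We get a moving loop at a frequent state. By
minimality it contains all traversals of $\ell_n$, i.e., $b$ follows $a$ in
$\ell_n$ too. Hence $w(\ell'')$ is a multiple of $w(\ell_n)$. Adding over the
cycles proves the claim. The claim also applies to each $S_v$ and $\ell_{|v|}$.

\emph{Two loops at $S$ with equal vectors represent the same element.} Let
$g,g'$ be their elements. If $v$ is active and $g(v)=g'(v)$, then we can close
both lifts at $v$ by a common part of $\ell_{|v|}$. So the difference $w^v$ of
the lifts is a multiple of $w(\ell_{|v|})$, which is a vector with non-zero
entries in all classes of $I-|v|$.

Suppose that $w^v=0$. Then $g$ and $g'$ agree on the children of $v$. If only
one child is active, then its difference is zero by~\eqref{eq:sum}. If both are
active, then $w^{v\epsilon}_d=0$ by~\eqref{eq:half}, hence again
$w^{v\epsilon}=0$. So all differences vanish, and $g=g'$ by
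Corollary~\ref{cor:odd}.

Consequently, loops at $S$ with at most $t$ steps represent $O(t)$ elements.
Take an ergodic extremal measure witnessing that $S$ is frequent. Then
$\gamma_{[0,t)}$ is a loop at $S$, up to initial and final segments of expected
length $o(t)$. So its entropy $h$ is zero, which contradicts extremality.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition~\ref{pr:caseB}]
Let $\mu\in\M_r$ be an ergodic extremal probability measure. Fix $\eps>0$ and an
integer $M_1\ge\max(M_0(\eps),1/\eps)$. Take $n$ divisible by $d$, put
$t=M_1b_n$, and denote $\gamma=\gamma_{[0,t)}$. By Lemma~\ref{lem:even}, there
is a number $M$, not depending on $n$, such that the reduced active lifts of
level $n$ having more than $M$ steps have expected total length at most
$C\eps t$.

Let $B_K$ be the set of bi-infinite paths whose $K$-state at the moment $0$ has
the following property. There are two edge $I$-paths of length at most $M$
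which represent different elements, continue this $K$-state without turning back
in the lifts of level at most $K$, and lead to the same $K$-state.

The sets $B_K$ decrease. For a path in their intersection, one pair works for
all $K$, so the pair is parallel. By Corollary~\ref{cor:odd} and
Lemma~\ref{lem:parity}(2), the state $S$ of such a path has a part $S_v$ that
belongs to a fixed countable set. If the intersection had positive measure for
some $\nu\in\M_r$, then one of these states would be frequent. So, by
Lemma~\ref{lem:frequent}, $\nu(B_K)\to0$ for every $\nu\in\M_r$. The $K$-state
is almost everywhere locally constant, so $\nu(B_K)$ is continuous on $\M_r$. By
Dini's theorem we can fix $K$, divisible by $d$, such that $\nu(B_K)\le\eps/M$
for all $\nu\in\M_r$.

Let $Z,Z'$ be the $(n+K)$-states at the moments $0$ and $t$. We claim that
$H(Z)+H(Z')=o(t)$ as $n\to\infty$. Given $\eps'>0$, choose $R$, not depending on
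$n$, such that $Rt\ge M_0(\eps')b_{n+K}$. By Lemma~\ref{lem:even}, the expected
number of active lifts of level $n+K$ that do not move during $[0,Rt)$ is at
most $C\eps'b_{n+K}$. If a lift inside an edge does not move, then neither do
its own lifts. Hence $\gamma_{[0,Rt)}$ determines all directions in $Z$ except
for at most $C\eps'b_{n+K}\le C\eps'2^Kt$ of them on average. The claim follows
from~\eqref{eq:past} and~\eqref{eq:shared}.

Let us now describe $g(\gamma)$. Record the following, using $Cb_n\le C\eps t$
bits:
\begin{enumerate}
\item the action on the active words of length $n$;
\item the sections at the inactive children of shorter active words, each of
which is $1$ or $s_{-\alpha}$;
\item for each active lift of level $n$, whether it makes a complete traversal,
and the reduced letters it performs before the first and after the last
complete traversal (all its reduced letters, if there is none).
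\end{enumerate}
Remove these letters, and the incomplete traversals, from the lifts. The
$K$-states at the ends of the remaining edge paths are determined by $Z$, $Z'$,
and the recorded data.

Call such an edge path \emph{exceptional} if it has more than $M$ steps, or
starts at a moment when the lift is in $B_K$. The expected number of paths of
the second kind is at most $t\mu^{(n)}(B_K)\le\eps t/M$. So all exceptional
paths, with their addresses, can be recorded using $C\eps t$ bits on average. By
the definition of $B_K$, the element represented by any other path is determined
by the $K$-states at its ends.

Thus $H(g(\gamma))\le C\eps t+o(t)$, where $C$ does not depend on $\eps$. Hence
$h(\mu)=0$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorem~\ref{th:bn}, it is enough to decide when $G_f$ has exponential
growth. If $f$ has a primitive renormalization $f'$, then $G_{f'}$ embeds into
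$G_f$, by Proposition~\ref{pr:model}. By Proposition~\ref{pr:caseA}, $G_f$ then
has subexponential growth if and only if $G_{f'}$ does. So we may replace $f$ by
$f_*$.

If $f_*=z^2$, then the group is cyclic. If $f_*$ is not renormalizable, then the
growth is subexponential by Propositions~\ref{pr:model} and~\ref{pr:caseA}. If
$f_*$ is split, then the growth is exponential for $\alpha\notin P$ by
Proposition~\ref{pr:exp}, and subexponential for $\alpha\in P$ by
Proposition~\ref{pr:caseB}.
\end{proof}

Corollary~\ref{cor:conj} follows, since $f_*=f$ for a non-renormalizable
polynomial, and $\alpha$ is never post-critical when the critical point is
periodic.

\end{document}
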